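\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Dp}{\mathrm{D_{perf}}}
\newcommand{\coh}{\mathbf{Coh}}
\newcommand{\qcoh}{\mathbf{QCoh}}
\newcommand{\Art}{\mathbf{Art}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\syn}{\mathrm{syn}}
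\newcommand{\dR}{\mathrm{dR}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Htil}{\widetilde H}
\newcommand{\Gh}{\widehat\Gamma}
\newcommand{\Prism}{\boldsymbol{\Delta}}
\newcommand{\isomor}{\xrightarrow{\sim}}
\newcommand{\kb}{\mathcal B}
\newcommand{\kc}{\mathcal C}
\newcommand{\ke}{\mathcal E}
\newcommand{\kn}{\mathcal N}
\newcommand{\ko}{\mathcal O}
\newcommand{\kt}{\mathcal T}
\newcommand{\kx}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fU}{\mathfrak U}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}

\begin{document}

\title[Derived Torelli Theorem over Artin rings]{Derived Torelli Theorem for deformations of K3 surfaces to all orders and in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K3 surfaces, derived categories, deformations, prismatic $F$-gauges}

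\begin{abstract}
Macr\`i and Stellari classified the first order non-commutative deformations of complex K3 surfaces up to Fourier--Mukai equivalence. We extend their theorem to deformations of any order, in characteristic zero, positive or mixed, and to arbitrary linear exact equivalences. In residue characteristic $p$ the period is a prismatic $F$-gauge of rank $24$, and the period map is an isomorphism of deformation functors for every $p$ and every height. We also prove Orlov's representability theorem for equivalences between infinitesimal deformations of smooth projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

By the Derived Torelli Theorem of Mukai and Orlov \cite{Mu,Or}, as completed in \cite{HMS}, the isometries of Mukai lattices which come from derived equivalences of complex projective K3 surfaces are exactly the orientation preserving Hodge isometries.

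The category of coherent sheaves on a K3 surface has $22$ deformation parameters, two more than the surface. Macr\`i and Stellari \cite[Thm.\ 1.1]{MS} showed that the theorem persists to first order in all these directions, for complex surfaces and for Fourier--Mukai equivalences with perfect kernel. They asked for a version to all orders, in the form of an isomorphism between a functor of categorical deformations and a functor of periods. We prove such a version, with no assumption on the characteristic and no Fourier--Mukai hypothesis.

\smallskip

We first describe the two sides of the statement; the details are in Sections \ref{subsec:category} and \ref{subsec:Mukai}. Let $k$ be either $\CC$ or an algebraically closed field of characteristic $p>0$, and let $\Lambda$ be $\CC$ or the ring of Witt vectors $W=W(k)$ accordingly. Let $\Art$ be the category of Artin local $\Lambda$-algebras with residue field $k$. A \emph{deformation} $\kx$ of a variety $X$ over $R\in\Art$ is a flat deformation of $\ko_X$ as a twisted presheaf of algebras, so it may be both non-commutative and gerby. It has a bounded derived category of coherent modules $\Db(\kx)$.

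When $X$ is a K3 surface we attach to $\kx$ a \emph{Mukai structure} $\Htil(\kx)$. For $k=\CC$ this is the Mukai lattice $\Htil(X,\ZZ)$ together with an isotropic line in $\Htil(X,\ZZ)\otimes R$ lifting $H^{2,0}(X)$. An isometry of Mukai structures is then an isometry of lattices matching the lines, and we call it \emph{admissible} if it preserves the orientation of the positive four-spaces. In characteristic $p$, the Mukai structure is a prismatic $F$-gauge of rank $24$ over $R$ with a quadratic form. An isometry is then \emph{admissible} if its reduction to $k$ is induced by a derived equivalence of the undeformed surfaces. In both cases admissibility concerns the closed fibres only.

\begin{thm}\label{thm:main1}
Let $X_1$ and $X_2$ be K3 surfaces over $k$ and let $\kx_i$ be a deformation of $X_i$ over $R\in\Art$, for $i=1,2$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] There is an $R$-linear exact equivalence $\Db(\kx_1)\isomor\Db(\kx_2)$.
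\item[(ii)] There is a Fourier--Mukai equivalence $\Db(\kx_1)\isomor\Db(\kx_2)$ with perfect kernel.
\item[(iii)] There is an admissible isometry $\Htil(\kx_1)\isomor\Htil(\kx_2)$.
\end{itemize}
Moreover, for every K3 surface $X$ over $k$, the period map $\kx\mapsto\Htil(\kx)$ is an isomorphism from the functor of deformations of $X$ to the functor of deformations of $\Htil(X)$.
\end{thm}

For $R=\CC[\epsilon]/(\epsilon^2)$, the equivalence of (ii) and (iii) is the theorem of \cite{MS}. As there, one gets a description of the group of autoequivalences (Corollary \ref{cor:auto}).

For supersingular surfaces and $p$ odd, admissibility has the same form as over $\CC$: it amounts to preserving an integral lattice of rank $24$ and its orientation (Proposition \ref{prop:ss}). For the other surfaces in characteristic $p$ we do not translate it into linear algebra, and Theorem \ref{thm:main1} is then a statement of Serre--Tate type. Some such condition on the closed fibres is unavoidable, because ordinary K3 surfaces have moduli and their crystals do not.

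\smallskip

The closest earlier results are the following. Kernels were lifted to first order by Toda \cite{Toda}, and to all orders, for kernels which are sheaves on complex manifolds, by Arinkin, Block and Pantev \cite{ABP}. In characteristic zero, Iwanari \cite{Iw} constructed a period map for deformations of a dg algebra, that is, for deformations along which a chosen generator lifts, and proved an infinitesimal Torelli theorem in the Calabi--Yau case. In positive and mixed characteristic, lifts of equivalences to commutative deformations were studied by Lieblich and Olsson \cite{LO} and by Rienks \cite{Ri}, and Bragg \cite{Br} proved a derived Torelli theorem for undeformed supersingular surfaces. Moore \cite{Mo} and Kurama \cite{Ku} compare commutative and gerby deformations with categorical ones; Kurama obtains all of the latter when $H^0(X,\wedge^2\kt_X)=0$, which fails for K3 surfaces. Finally, for $p$ odd, Langer and Zink \cite{LZ} and Lau \cite{Lau} classified the deformations of a K3 surface as a scheme by displays of rank $22$. The last assertion of Theorem \ref{thm:main1} is a categorical counterpart of their result. It relies on the deformation theory of $F$-gauges due to Gardner and Madapusi \cite{GM}.

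\smallskip

The passage from (i) to (ii) has nothing to do with K3 surfaces. It is a case of the following extension of Orlov's theorem \cite{Or}, proved in Section \ref{subsec:proof2}. Orlov's proof rests on ample line bundles, which need not lift to $\kx$.

\begin{thm}\label{thm:main2}
Let $X_i$ be a smooth projective variety of positive dimension over $k$ and let $\kx_i$ be a deformation of $X_i$ over $R_i\in\Art$, for $i=1,2$. Every $\Lambda$-linear exact equivalence $F:\Db(\kx_1)\to\Db(\kx_2)$ is linear over a unique isomorphism $R_1\cong R_2$. Once these rings are identified, $F$ is isomorphic to a Fourier--Mukai functor with perfect kernel, whose reduction is an equivalence $\Db(X_1)\to\Db(X_2)$.
\end{thm}

Section \ref{sec:examples} treats supersingular surfaces and formal deformations. Appendix \ref{sec:two} contains an additional argument needed when $p=2$.

\smallskip

Varieties are connected and K3 surfaces are projective. We write $\fm$ for the maximal ideal of $R$, and $k[\epsilon]$ for the dual numbers.

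\section{Exact equivalences and Fourier--Mukai kernels}

In this section we prove Theorem \ref{thm:main2}. We lift the restriction of $F$ to coherent modules to a functor with values in complexes, obtain a kernel from this lift, and then compare the two functors on the whole derived category.

\subsection{The deformed categories}\label{subsec:category}

Let $X$ be a smooth projective variety of positive dimension. Fix a finite cover $\fU$ by non-empty affine open sets, closed under intersections. Let $\fx$ be the $k$-linear category with set of objects $\fU$, where $\fx(U,V)=\ko_X(V)$ if $V\subseteq U$ and $\fx(U,V)=0$ otherwise.

A \emph{deformation} $\kx$ of $X$ over $R$ is an $R$-linear category $\fa$ with the same objects and flat modules of morphisms, together with an identification $\fa\otimes_Rk=\fx$. We write $\Def_X(R)$ for the set of isomorphism classes. Put $A_U=\fa(U,U)$. Choosing lifts of $1\in\fx(U,V)$ gives homomorphisms $A_U\to A_V$ which compose correctly up to conjugation by a cocycle of units. Thus $\kx$ is the same as a twisted presheaf deforming $\ko_X$ (see \cite{Lo1,DLL}). Taking opposite algebras and tensor products over $R$ defines $\kx^\op$ and $\kx_1\times\kx_2$.

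The rings $A_U$ are Noetherian and the maps $A_U\to A_V$ are flat on both sides, since this holds modulo $\fm$. A left $\fa$-module $M=(M_U)$ is \emph{quasi-coherent} if the maps $A_V\otimes_{A_U}M_U\to M_V$ are bijective, and \emph{coherent} if moreover each $M_U$ is finitely generated. We get abelian categories $\qcoh(\kx)$ and $\coh(\kx)$, and we put $\Db(\kx)=\Db(\coh(\kx))$. For $R=\CC[\epsilon]$ these are the categories used in \cite{Toda,MS}.

The functor $M\mapsto M_U$ on $\qcoh(\kx)$ has an exact fully faithful right adjoint $j_U$, with $(j_UN)_V=A_{U\cap V}\otimes_{A_U}N$. Every $M$ has a finite \v Cech resolution by sums of the modules $j_UM_U$. This has the same formal consequences as for a separated Noetherian scheme.
\begin{itemize}
\item[(a)] The category $\D(\kx):=\D(\qcoh(\kx))$ is the full subcategory of $\D(\fa)$ of complexes with quasi-coherent cohomology. As an $R$-linear stable $\infty$-category, it is the finite limit of the $\D(A_U)$. We write $\Dp(\kx)$ for the subcategory of objects $M$ with all $M_U$ perfect.
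\item[(b)] Every quasi-coherent module is the union of its coherent submodules. Indeed, this holds for modules killed by $\fm$, and it passes to extensions because, by (a), $\Ext^1(N,-)$ commutes with filtered colimits for $N$ coherent. Hence $\Db(\kx)$ is a full subcategory of $\D(\kx)$.
\item[(c)] The $R$-linear colimit preserving $\infty$-functors $\Phi:\D(\kx_1)\to\D(\kx_2)$ correspond to kernels $\ke\in\D(\kx_1^\op\times\kx_2)$, by
\[
\ke_{U\times V}=\Phi(j_UA_U)_V,\qquad \Phi(M)_V=\operatorname{holim}_U\ \ke_{U\times V}\otimes^{\mathbf L}_{A_U}M_U.
\]
This is Morita theory for the functors $\Phi\circ j_U$, combined with the \v Cech resolution. These functors, and their restrictions to $\Db$, are the \emph{Fourier--Mukai functors}.
\end{itemize}

Let $\iota^*=k\otimes_R^{\mathbf L}(-)$ and let $\iota_*$ be its right adjoint. The \emph{reduction} $\Phi_0$ of a Fourier--Mukai functor $\Phi$ is its base change to $k$. It has kernel $\iota^*\ke$, and $\Phi\iota_*\cong\iota_*\Phi_0$, $\iota^*\Phi\cong\Phi_0\iota^*$.

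\begin{lem}\label{lem:Nak}
{\rm (i)} An object $M\in\D(\fa)$ is zero, has quasi-coherent cohomology, or is perfect, as soon as $\iota^*M$ has the same property.

{\rm (ii)} If $\Phi_0$ is an equivalence, then so is $\Phi$, and it restricts to equivalences on $\Db$ and on $\Dp$.
\end{lem}

\begin{proof}
A composition series of $R$ exhibits every complex $N$, functorially, as a finite iterated extension of copies of $\iota_*\iota^*N$. So $\iota^*$ is conservative, and we may apply this to the maps $A_V\otimes_{A_U}M_U\to M_V$. Also $\RHom(M_U,-)$ is an iterated extension of copies of $\RHom(\iota^*M_U,\iota^*(-))$, so it commutes with sums if $\iota^*M_U$ is perfect. This proves (i).

In (ii), adjunction shows that $\Phi$ is bijective on all groups $\Hom(M,\iota_*N)$, so it is fully faithful. Its image contains all objects $\iota_*N$, so it is an equivalence. Finally, $\Dp(\kx_i)$ consists of the compact objects, and $\Db(\kx_i)$ is generated by $\iota_*\Db(X_i)=\iota_*\Dp(X_i)$.
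\end{proof}

The next lemma is our substitute for an ample line bundle.

\begin{lem}\label{lem:negative}
Every $M\in\coh(\kx)$ is a quotient of some $N\in\coh(\kx)$ with $\Hom(M,N)=0$.
\end{lem}

\begin{proof}
The support of a coherent module is the union of the supports of the quotients in any finite filtration whose quotients are killed by $\fm$. We first claim that, if $L\subseteq N$ are coherent and $x$ is a closed point in the support of $L$, then there is $N'\subseteq N$, not containing $L$, with $N/N'$ supported at $x$.

Indeed, $L/\fm L$ has the same support as $L$, so there is $L'\subset L$ with $L/L'\cong k(x)$. Choose $N'$ maximal with $N'\cap L=L'$. Then $E=N/N'$ is an essential extension of $k(x)$. The submodule $E[\fm]$ killed by $\fm$ is an essential extension of $k(x)$ in $\coh(X)$, so it is supported at $x$ by the Artin--Rees lemma. Each $E[\fm^{i+1}]/E[\fm^i]$ embeds in a finite sum of copies of $E[\fm]$, and the claim follows.

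Fix $U\in\fU$ and a surjection $A_U^r\to M_U$. By (b), the fibre product $j_UA_U^r\times_{j_UM_U}M$ has a coherent submodule $N$ with $N_U=A_U^r$. The $R$-module $\Hom(M,N)$ has finite length, and we choose $N$ so that this length is minimal. Suppose there is a non-zero map $M\to N$, with image $L$. If $L_U=0$, the support of $L$ misses $U$. If $L_U\neq0$, then $L_U[\fm]$ is a non-zero submodule of a free $\ko_X(U)$-module, so the support of $L$ is $X$, which differs from $U$. In both cases the claim applies at a point $x\notin U$. It gives $N'$ with $N'_U=N_U$ and $\Hom(M,N')\subsetneq\Hom(M,N)$, a contradiction.

So $\Hom(M,N)=0$, and $N\to M$ is surjective over $U$. Now take the sum over all $U\in\fU$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}\label{subsec:proof2}

\emph{Step 1: the base ring.} We show that every endomorphism $\eta$ of the identity of $\Db(\kx)$ which commutes with the shift is multiplication by a unique element of $R$. This gives the first assertion of the theorem.

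By (b), the restriction of $\eta$ to $\coh(\kx)$ extends to $\qcoh(\kx)$, on which $R$ acts faithfully. As $j_U$ is fully faithful, $\eta$ acts on its image by a central element $z_U\in A_U$. Naturality for $M\to j_UM_U$ shows that $\eta$ acts on every $M_U$ by $z_U$, so $z_U$ maps to $z_V$ for $V\subseteq U$. If all $z_U$ lie in $\fm^iA_U$, their classes form a global section of $(\fm^i/\fm^{i+1})\otimes\ko_X$, which is constant. By induction on $i$, the $z_U$ come from one element of $R$. Subtracting it, we may assume that $\eta$ vanishes on $\coh(\kx)$.

Let $K$ be a complex in degrees $[a,n]$, with $a<n$. Lemma \ref{lem:negative}, applied to $K^n$, gives a triangle $N[-n]\to K\to K'$ with $\Hom(K,N[-n])=0$, where $K'$ has cohomology in degrees $[a,n-1]$. By induction $\eta_{K'}=0$. Then $\eta_K$ factors through $N[-n]$, and so it is zero.

\smallskip

\emph{Step 2: lifting to complexes.} From now on $R_1=R_2=R$ and $F$ is $R$-linear. Put $\kc=\coh(\kx_1)$. We use a standard rectification argument (compare \cite{Ke}). Represent each $F(M)$, for $M\in\kc$, by a K-injective complex $I_M$ of $\fa_2$-modules. Let $\kb$ be the $R$-linear dg category with the same objects as $\kc$ and with
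\[
\kb(M,N)=\tau^{\le0}\Hom^\bullet(I_M,I_N)\times_{\Hom(FM,FN)}\kc(M,N).
\]
The projection $\kb\to\kc$ is a quasi-equivalence, since $\Hom(FM,FN[i])=0$ for $i<0$. As $\fa_2$ is flat over $R$, so is $\kb\otimes_R\fa_2\to\kc\otimes_R\fa_2$. Hence the dg module $I$ over $\kb\otimes_R\fa_2$ is quasi-isomorphic to one coming from $\kc\otimes_R\fa_2$. In other words, there is an $R$-linear functor $T$ from $\kc$ to complexes of $\fa_2$-modules which induces $F|_\kc$.

Let $0\to M'\to M\to M''\to0$ be exact in $\kc$. The chain map $\mathrm{Cone}(TM'\to TM)\to TM''$ extends $TM\to TM''$. Since $F$ is exact, some isomorphism in $\D(\fa_2)$ does the same, and the two agree because $\Hom(FM'[1],FM'')=0$. Thus the total complex of $TM'\to TM\to TM''$ is acyclic.

Moreover, there is $c$ such that $H^i(TM)=0$ for all $i>c$ and all $M\in\kc$. It is enough to see this for $M\in\coh(X_1)$. The structure sheaf of the diagonal of $X_1$ is a direct summand, in the derived category, of a bounded complex of vector bundles $P_j\boxtimes Q_j$. So $M$ is a summand of an iterated extension of the objects $\mathbf R\Gamma(M\otimes P_j)\otimes Q_j[j]$, and these are sums of objects from a finite list which does not depend on $M$.

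\smallskip

\emph{Step 3: the kernel.} Extend $T$ to $\qcoh(\kx_1)$ by filtered colimits. The two properties just proved persist, and $T$ commutes with direct sums. Extend it further to complexes, using direct sum totalization. By the first property, $T$ sends bounded acyclic complexes to acyclic ones.

Let $K$ be acyclic and bounded above. For large $m$ the stupid truncation $\sigma^{\ge-m}K$ has cohomology only in degree $-m$, so $T(\sigma^{\ge-m}K)$ has cohomology in degrees at most $c-m$. Passing to the colimit, $TK$ is acyclic. An arbitrary acyclic complex is the colimit of its truncations $\tau^{\le n}$, so $T$ preserves all acyclic complexes.

The functor $T$ commutes with cones, with sums, and with tensoring by complexes of free $R$-modules. It therefore induces an $R$-linear colimit preserving functor $\Phi:\D(\kx_1)\to\D(\fa_2)$. Its values lie in $\D(\kx_2)$, as this is so for coherent modules. By (c), $\Phi$ is a Fourier--Mukai functor, and $\Phi|_\kc\cong F|_\kc$.

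\smallskip

\emph{Step 4: comparison.} We use \cite[Prop.\ 2.16]{Or}, in the improved form due to Canonaco and Stellari \cite{CS} and stated in the section ``Sibling functors'' of \cite{St}: if an abelian category $\kc$ has the property in Lemma \ref{lem:negative}, and two exact functors out of $\Db(\kc)$, one of them fully faithful, have isomorphic restrictions to $\kc$, then they are isomorphic. Hence $F\cong\Phi$ on $\Db(\kx_1)$.

Since $\iota_*\Phi_0\cong\Phi\iota_*$, the functor $\Phi_0$ sends $\Db(X_1)$ to $\Db(X_2)$. So its kernel is perfect \cite[Sect.\ 8]{Toen}, and by Lemma \ref{lem:Nak} so is the kernel of $\Phi$. Let $\Phi'$ be obtained in the same way from $F^{-1}$. Then $\iota_*\Phi_0'\Phi_0\cong\iota_*$ on $\coh(X_1)$, so $\Phi'_0\Phi_0$ is isomorphic to the identity on $\coh(X_1)$. By \cite[Cor.\ 5.23]{HFM} its kernel is $\ko_\Delta$. The same holds for $\Phi_0\Phi_0'$, and $\Phi_0$ is an equivalence.\qed

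\section{Deformations and their periods}

We now turn to K3 surfaces. We show that a derived equivalence transports deformations, and we construct a period map compatible with this transport. The compatibility lets us compute the differential of the period map from the commutative directions alone.

\subsection{Lifting equivalences}

Let $X$ be a K3 surface. In every characteristic the Hochschild--Kostant--Rosenberg (HKR) spectral sequences degenerate for parity reasons. So $\HH^i(X)$ has dimension $1,0,22,0,1$ for $i=0,\dots,4$, and likewise for $\HH_i(X)$ with $i=-2,\dots,2$.

By \cite[Sect.\ 7]{LV1} we have $\HH^*(\fx)\cong\HH^*(X)$. Since $\HH^3=0$, deformations of $\fx$ are unobstructed. Since $\HH^1=0$, their automorphisms are inner, and so they lift along surjections in $\Art$. By Schlessinger's criterion, $\Def_X$ is pro-represented by
\[
S=\Lambda[[y_1,\dots,y_{22}]].
\]

We recall the obstruction theory for complexes \cite{Lo2}. Let $R'\to R$ be a surjection whose kernel $I$ is killed by the maximal ideal, let $\fa'$ be a flat $R'$-linear category, and let $K\in\D^-(\fa'\otimes R)$ have reduction $K_0$. Lift the terms and the differential of a projective resolution of $K$. The square of the lifted differential gives a class in $\Ext^2(K_0,K_0)\otimes I$, natural in the extension $R'\to R$, which vanishes if and only if $K$ lifts. The lift is unique up to isomorphism if $\Ext^1(K_0,K_0)=0$.

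The first order case over $\CC$ of the next result is due to Toda \cite{Toda}.

\begin{prop}\label{prop:lift}
Let $\Psi:\Db(X_1)\to\Db(X_2)$ be an equivalence of K3 surfaces, with kernel $\ke$. There is an isomorphism $\Psi_*:\Def_{X_1}\to\Def_{X_2}$ such that $\ke$ lifts to $\kx_1^\op\times\kx_2$ if and only if $\kx_2\cong\Psi_*\kx_1$. The lift is unique up to isomorphism, it is perfect, and it is the kernel of an equivalence.
\end{prop}

\begin{proof}
The last sentence follows from $\Ext^i(\ke,\ke)\cong\HH^i(X_2)$ and Lemma \ref{lem:Nak}.

Given $\kx_1$, suppose that $\ke$ lifts both for $\kx_2$ and for $\kx_2'$. We get an equivalence $\Theta:\D(\kx_2)\to\D(\kx_2')$ reducing to the identity. Both $\Theta(j_UA_U)$ and $j_UA'_U$ lift $j_U\ko(U)$, which has no higher self-extensions, so they are isomorphic as lifts. The modules $\Hom(j_UA_U,j_VA_V)\cong A_V^\op$, for $V\subseteq U$, with their composition, form the linear category defining $\kx_2^\op$. Hence $\Theta$ gives an isomorphism of deformations $\kx_2^\op\cong(\kx_2')^\op$, and $\kx_2\cong\kx_2'$.

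We prove that $\kx_2$ exists by induction on the length of the base. Let $R'\to R$ have kernel $I\cong k$. Let $\kx_1'$ be given over $R'$, and suppose that $\kx_2$ and the lift of $\ke$ have been found over $R$. We regard all deformations as pulled back from universal ones. The lifts to $R'$ of the classifying map of $\kx_2$ form a torsor under $\HH^2(X_2)$, and each of them gives an obstruction in $\Ext^2(\ke,\ke)$. Apply naturality to the two projections of $R'\times_kk[\epsilon]$ and to its addition map to $R'$. It shows that translating the lift by $v$ adds to the obstruction the class $o(v)$ which obstructs lifting $\ke$ to the pair of first order deformations $(0,v)$. It also shows that $o$ is linear. By the previous paragraph $o$ is injective, and hence bijective, as both spaces have dimension $22$. So some lift has zero obstruction.

By uniqueness, $\kx_1\mapsto\kx_2$ is a morphism of functors, with inverse $(\Psi^{-1})_*$.
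\end{proof}

Taking $\Psi=\mathrm{id}$, we see that nothing depends on the cover $\fU$. To apply Hochschild theory we need enough perfect complexes. The following argument is that of Lowen and Van den Bergh \cite{LV2}, arranged so that it covers mixed characteristic.

\begin{lem}\label{lem:perf}
Let $\kx$ be a deformation of a smooth projective variety. Then $\Dp(\kx)$ generates $\D(\kx)$, is smooth and proper over $R$, and commutes with base change in $R$. The value of a localizing invariant on $\Dp(\kx)$ is the homotopy limit of its values on the $A_U$.
\end{lem}

\begin{proof}
Let $Z\subseteq U$ be the zero locus of $f_1,\dots,f_r\in\ko_X(U)$. We have $[\fm^iA_U,A_U]\subseteq\fm^{i+1}A_U$. So lifts of the $f_i$ define a homomorphism $\fg\to A_U$, where $\fg$ is a free nilpotent Lie ring on $r$ generators; it is free of finite rank over $\ZZ$. The Chevalley--Eilenberg complex $K=A_U\otimes_\ZZ\wedge^\bullet\fg$ is perfect. If $f_i(x)\ne0$, the $i$-th generator acts on the fibre of $K$ at $x$ both invertibly and null-homotopically. If $x\in Z$, this fibre has non-zero $H_0$. So $\iota^*K$ has support $Z$, and therefore generates the complexes on $U$ supported on $Z$. By Lemma \ref{lem:Nak}, $K$ generates the complexes of $A_U$-modules whose reduction is supported on $Z$.

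These local generators are the only input of the Thomason--Neeman gluing argument (see \cite{LV2}). It gives a compact generator $G$ of $\D(\kx)$, and Mayer--Vietoris squares for localizing invariants. The base change of $G$ is again a generator. In particular, the dg algebra $\RHom(G,G)$ is smooth and proper modulo $\fm$. It is so over $R$, because perfectness can be tested modulo $\fm$ as in Lemma \ref{lem:Nak}.
\end{proof}

\subsection{Mukai structures}\label{subsec:Mukai}

In characteristic $p$ we write $R^\syn$ for the syntomification of $R$ \cite{Bh,GM}. A vector bundle $H$ on it, or \emph{prismatic $F$-gauge}, has a de Rham realization $H_\dR$, which is a free $R$-module with a Hodge filtration.

\begin{definition}
For $k=\CC$, a \emph{Mukai structure} over $R$ is a lattice $H$ isometric to the Mukai lattice, with an isotropic direct summand $F^1$ of rank one in $H_\dR:=H\otimes R$. In characteristic $p$, it is a vector bundle $H$ on $R^\syn$ with a non-degenerate quadratic form, whose Hodge filtration has graded pieces of ranks $1,22,1$ in degrees $1,0,-1$.
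\end{definition}

In both cases $H_\dR$ is filtered by $F^1\subset F^0=(F^1)^\perp$. For a Mukai structure $H$ over $k$, let $\Def_H$ be the functor of its deformations.

\begin{thm}[Gardner--Madapusi]\label{thm:GM}
Deformations of $H$ have no non-trivial automorphisms, and $\Def_H$ is pro-represented by a power series ring over $\Lambda$. For a deformation $H'$ over $k[\epsilon]$ there is a canonical identification $H'_\dR=H_\dR\otimes k[\epsilon]$, and the position of the line $F^1$ gives an isomorphism
\[
\Def_H(k[\epsilon])\cong\Hom(F^1,F^0/F^1).
\]
In characteristic $p$ the identification is functorial in vector bundles on $k[\epsilon]^\syn$ and respects tensor products.
\end{thm}

\begin{proof}
For $k=\CC$, the functor $\Def_H$ is the completion of a smooth quadric at a point. In characteristic $p$, let $G$ be the split orthogonal group of rank $24$, which is smooth over $\ZZ_p$, and let $\mu$ be the minuscule cocharacter $(1,0,\dots,0,-1)$. A Mukai structure is a $G$-torsor of type $\mu$ on $R^\syn$. By \cite[Thm.\ D]{GM}, such torsors on $R^\syn\otimes\ZZ/p^n$ form a smooth $p$-adic formal Artin stack. In the limit over $n$ this gives Schlessinger's gluing condition. By \cite[Thm.\ G]{GM}, lifts along a nilpotent divided power thickening correspond to lifts of the Hodge filtration inside the canonical crystalline lift of the de Rham realization. We apply this to square-zero extensions with trivial divided powers. The groupoid of lifts is then the set of isotropic lifts of $F^1$, and all assertions follow.
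\end{proof}

We construct $\Htil(\kx)$ from Hochschild homology, and treat two situations together. If $k=\CC$, put $B=R$ and $\mathsf H=\HH(-/R)$. In characteristic $p$, let $B$ be an $R$-algebra which is quasiregular semiperfectoid (\emph{qrsp}) in the sense of \cite{BMS2}, and put $\mathsf H=\THH$. In both cases $\mathsf H$ is a symmetric monoidal functor from $B$-linear stable categories to $\mathsf H(B)$-modules with circle action, and $\mathsf H(\kc)\otimes_{\mathsf H(B)}B=\HH(\kc/B)$. The ring $\mathsf H(B)$ is connective, with $\pi_0=B$ and no odd homotopy \cite[Thm.\ 7.1]{BMS2}. Put
\[
M(\kc)=\bigoplus_i\pi_{2i}\mathsf H(\kc)^{hS^1},\qquad\Gh=M(B),\qquad\Gh^\circ=\bigoplus_i\pi_{2i}\mathsf H(B)^{tS^1}.
\]
An object $E\in\kc$ has a Chern character $\ch(E)\in M(\kc)_0$. In characteristic $p$ there are two graded homomorphisms $\can,\varphi:\Gh\to\Gh^\circ$, the second being the cyclotomic Frobenius \cite{NS}. The K\"unneth and duality arguments below are of the kind used in \cite{AMN}.

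\begin{lem}\label{lem:M}
Let $\kx$ be a deformation of a K3 surface and let $\kc=\Dp(\kx)\otimes_RB$.

{\rm (i)} The graded $\Gh$-module $M(\kc)$ is free, with $1,22,1$ generators in degrees $1,0,-1$. It commutes with base change, and $M(\kc)\otimes_{\Gh}B=\bigoplus_i\HH_{2i}(\kc/B)$.

{\rm (ii)} It has a perfect symmetric bilinear form, invariant under equivalences, such that $\langle\ch(E),\ch(E')\rangle=-\chi(E,E')$ for $E,E'\in\Dp(\kx)$.

{\rm (iii)} In characteristic $p$, the Frobenius gives an isometry $\varphi^*M(\kc)\cong\can^*M(\kc)$.
\end{lem}

\begin{proof}
(i) By Lemma \ref{lem:perf}, $\HH(\Dp(\kx)/R)$ is a perfect complex with reduction $\HH(X)$. The latter lies in even degrees, so the homology is free. The $\mathsf H(B)$-module $\mathsf H(\kc)$ is dualizable, hence bounded below. The spectral sequence
\[
\HH_*(\kc/B)\otimes_B\pi_*\mathsf H(B)\Longrightarrow\pi_*\mathsf H(\kc)
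\]
given by the Postnikov tower of $\mathsf H(B)$ degenerates by parity, and so does the homotopy fixed point spectral sequence. Thus a basis of $\HH_*(\kc/B)$ lifts to $M(\kc)$. Any lift defines an equivariant map $\bigoplus\mathsf H(B)[2d_a]\to\mathsf H(\kc)$, which is an equivalence because it is one after tensoring with $B$. This proves (i). The argument also applies to $\kc^\op$, and gives the K\"unneth formula for $M$ on tensor products of these categories.

(ii) The functor $\mathrm{ev}=\RHom:\kc^\op\otimes\kc\to\Dp(B)$ and the diagonal bimodule $\Delta\in\kc\otimes\kc^\op$ make $\kc^\op$ dual to $\kc$. So $M(\kc^\op)$ is dual to $M(\kc)$. Reversing the cyclic bar construction gives an equivalence $\mathsf H(\kc)\cong\mathsf H(\kc^\op)$. It is natural, multiplicative and involutive, and it respects the circle action and the Frobenius up to the inversion of $S^1$. On $\Gh_i$ it acts by $(-1)^i$; in characteristic $p$ this is \cite[Prop.\ 9.14]{BMS2}. Multiplying by $(-1)^i$ in degree $i$, we get a $\Gh$-linear isomorphism $r:M(\kc)\to M(\kc^\op)$ preserving Chern characters. Put
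\[
\langle a,b\rangle=-\mathrm{ev}(r(a)\otimes b).
\]
This form is perfect, with dual tensor $q=-(1\otimes r)\ch(\Delta)$. Only the symmetry remains to be proved.

Let $\tau$ exchange the two factors. Then $\tau(r\otimes r)\ch(\Delta)=\ch(\Delta^\vee)$, where $\Delta^\vee$ is the dual bimodule. Both $\Delta^\vee$ and $\Delta[-2]$ come from lifts to $\kx^\op\times\kx$ of $\ko_\Delta^\vee\cong\ko_\Delta[-2]$. They are isomorphic, since $\HH^1(X)=0$. Hence $\tau\,\ch(\Delta)=(r\otimes r)\ch(\Delta)$, and $\tau q=-(r\otimes1)\tau\,\ch(\Delta)=q$.

(iii) The Frobenius gives a map $\varphi^*M(\kc)\to\can^*M(\kc)$ of free modules of the same rank. It is multiplicative and commutes with $r$. It fixes Chern characters, since these factor through the cyclotomic trace. So it sends the perfect tensor $q$ to $q$, and it is an isometric isomorphism.
\end{proof}

\noindent\emph{The complex case.} Here $\Gh=R[t]$ with $\deg t=-1$. So $M(\kc)$ amounts to the module $\HP_0(\kx/R)$ with a filtration $F^1\subset F^0=(F^1)^\perp$. By Goodwillie's theorem \cite{Go}, periodic cyclic homology over $\CC$ is invariant under nilpotent extensions of algebras. With Lemma \ref{lem:perf} this gives $\HP(\kx/\CC)\cong\HP(X/\CC)$.

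We identify $\HP_0(X/\CC)$ with $\Htil(X,\CC)$ by the HKR isomorphism \cite{We}, multiplied by $\sqrt{\mathrm{td}(X)}$ and normalized so that $\ch$ becomes the Mukai vector $v$. An equivalence $\Psi$ with kernel $\ke$ then acts by the usual cohomological transform $\Psi_H$, since both actions are characterized by sending $v(\ko_\Delta)$ to $v(\ke)$ when applied to one K\"unneth factor (compare \cite[Thm.\ 1.2]{MS}). The map $\HP(\kx/\CC)\to\HP(\kx/R)$ yields
\[
\Htil(X,\ZZ)\otimes R\longrightarrow\HP_0(\kx/R),
\]
which is an isomorphism because it is one modulo $\fm$. Chern characters come from $\HP(-/\CC)$, so they are constant in this trivialization. The same holds on $\kx^\op\times\kx$, so $q$ is constant. As $r$ acts on $H^{2i}(X)$ by $(-1)^i$, our form is the Mukai pairing. We define $\Htil(\kx)$ to be $\Htil(X,\ZZ)$ with the line $F^1$.

\medskip

\noindent\emph{The case of characteristic $p$.} Let $(\Prism_B,I)$ be the prism of a qrsp ring $B$, with Nygaard filtration $\kn^\bullet$ and Breuil--Kisin twists $\{i\}$. Put
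\[
\Gamma=\bigoplus_{i\in\ZZ}\kn^i\Prism_B\{i\},\qquad\Gamma^\circ=\bigoplus_{i\in\ZZ}\Prism_B\{i\}.
\]
Let $\can,\varphi:\Gamma\to\Gamma^\circ$ be the inclusion and the divided Frobenius. The stack $B^\syn$ is obtained from $\mathrm{Spf}(\Gamma)/\mathbb G_m$ by gluing the two open substacks defined by these maps \cite[Sect.\ 5.5, 6.1]{Bh}. Call \emph{$\varphi$-module} a finite free graded module $M$ with an isomorphism $\varphi^*M\cong\can^*M$. Then $\varphi$-modules over $\Gamma$ form a full tensor subcategory of the vector bundles on $B^\syn$.

The rings $\Gh$ and $\Gh^\circ$, with their two maps, are the Nygaard completions of $\Gamma$ and $\Gamma^\circ$, by \cite[Thm.\ 13.1]{BS} and \cite[Sect.\ 6]{BL}. The completion can be undone with the Frobenius, a familiar device in Dieudonn\'e theory (compare \cite{ALB}).

\begin{lem}\label{lem:decomplete}
Base change is an equivalence from $\varphi$-modules over $\Gamma$ to $\varphi$-modules over $\Gh$.
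\end{lem}

\begin{proof}
Since $\varphi(\kn^j\Prism_B\{i\})\subseteq I^{j-i}\Prism_B\{i\}$ for $j\geq i$, and $\Prism_B$ is $I$-adically complete, $\varphi$ extends to $\widetilde\varphi:\Gh\to\Gamma^\circ$. For a $\varphi$-module $M$ over $\Gh$ put $P=\widetilde\varphi^*M$. Then $P\otimes\Gh^\circ\cong\can^*M$, and we define $M'=M\times_{\can^*M}P$. As $\Gamma=\Gh\times_{\Gh^\circ}\Gamma^\circ$, this recovers a $\varphi$-module over $\Gamma$ from its base change.

For arbitrary $M$, take a homogeneous basis $(e_a)$ and an integer $m\geq1$ larger than all differences of its degrees. Choose homogeneous $e'_a\in P$ congruent to $e_a$ modulo $\kn^m$. The coefficients of $e'_a-e_a$ in the basis $(e_a)$ lie in $\Gh$ by the choice of $m$, so $e'_a\in M'$. The transition matrix has determinant $1$ modulo $\kn^1$. This ideal lies in the Jacobson radical of the completion, and also of $\Prism_B$, because $a\in\kn^1$ implies $a^p\in(p,I)$. So $(e_a')$ is a basis of both $M$ and $P$, and hence of $M'$. It follows that $M'\otimes\Gh=M$ and $\varphi^*M'=P=\can^*M'$.
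\end{proof}

Suppose first that $R$ is a complete intersection. Then $R$ is quasisyntomic, and a vector bundle on $R^\syn$ is the same as a compatible system of vector bundles on $B^\syn$, for all qrsp $R$-algebras $B$ or for the \v Cech nerve of one qrsp cover (see \cite{Bh,GM}). Lemmas \ref{lem:M} and \ref{lem:decomplete} thus define a vector bundle $\Htil(\kx)$ on $R^\syn$, with a perfect symmetric form. It commutes with base change between complete intersections, and every perfect complex gives a morphism $\ch(E):\ko\to\Htil(\kx)$. For $p$ odd we use the quadratic form $\frac12\langle a,a\rangle$. For $p=2$ a canonical quadratic form, preserved by equivalences, is constructed in Appendix \ref{sec:two}. Over $k$ the de Rham realization is $\HP_0(X/k)$, with graded pieces $\HH_{2i}(X)$ (see \cite[Thm.\ 6.7]{BMS2}).

For general $R$, the classifying map of $\kx$ factors through one of the complete intersections
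\[
S_n=S/(p^n,y_1^n,\dots,y_{22}^n).
\]
We define $\Htil(\kx)$ by pulling back from $S_n$. The result depends neither on $n$ nor on the coordinates, by compatibility with base change.

\medskip

In every characteristic we now have a \emph{period map} $\wp_X:\Def_X\to\Def_{\Htil(X)}$. An equivalence $\Psi:\Db(X_1)\to\Db(X_2)$ induces an isometry $\Psi_H:\Htil(X_1)\to\Htil(X_2)$, and
\begin{equation}\label{eqn:equiv}
\wp_{X_2}\circ\Psi_*=(\Psi_H)_*\circ\wp_{X_1}.
\end{equation}
Indeed, the lift of $\Psi$ in Proposition \ref{prop:lift} induces an isometry $\Htil(\kx_1)\to\Htil(\Psi_*\kx_1)$ lifting $\Psi_H$. In characteristic $p$ one applies this over the rings $S_n$ and pulls back.

\subsection{Proof of Theorem \ref{thm:main1}}

We start with the last assertion. The source and the target of $\wp_X$ are both formally smooth of relative dimension $22$ over $\Lambda$. So it suffices to show that the differential
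\[
d\wp_X:\HH^2(X)\longrightarrow\Hom(\HH_2(X),\HH_0(X))
\]
is surjective.

\begin{lem}\label{lem:comm}
The composition of $d\wp_X$ with the map $H^1(X,\kt_X)\to\HH^2(X)$ given by deformations of the scheme $X$ is injective.
\end{lem}

\begin{proof}
Let $\kx$ be a scheme over $R=k[\epsilon]$ deforming $X$, with Kodaira--Spencer class $\kappa$. If $k=\CC$, then HKR identifies $\HP_0(\kx/R)$ with $H^*_\dR(\kx/R)$, our trivialization with the Gauss--Manin one, and $F^1$ with $H^0(\Omega^2_{\kx/R})$. The statement is then the classical local Torelli theorem.

In characteristic $p$, choose a section $s$ of $\kx$ over $R$. For an $R$-algebra $B$, let $\overline\HH(B)$ and $C_i(B)$ be the fibres of the split surjections
\[
s^*:\HH(\kx_B/k)\to\HH(B/k),\qquad s^*:\mathbf R\Gamma(\kx_B,\wedge^iL_{\kx_B/k})\to\wedge^iL_{B/k}.
\]
The HKR filtration on $\overline\HH(B)$ has graded pieces $C_i(B)[i]$. In turn, $C_i(B)$ is an iterated extension of the complexes $\wedge^aL_{B/k}\otimes_R\mathbf R\Gamma(\Omega^{i-a}_{\kx/R})$, with the summand $H^0(\ko_\kx)$ omitted. If $B$ is qrsp, then $\wedge^aL_{B/k}$ is a flat module in cohomological degree $-a$. So $C_0(B)$ lies in degree $2$, $C_1(B)$ in degree $1$, and $C_2(B)$ in degrees $0$ and $2$. Thus $\pi_2\overline\HH(B)$ is $\pi_2$ of the second step of the filtration, and we get natural maps
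\begin{equation}\label{eqn:edge}
\HH_2(\kx_B/k)\longrightarrow\pi_2\overline\HH(B)\longrightarrow H^0(C_2(B)).
\end{equation}
For $B=k$ the composition is the isomorphism $\HH_2(X)\cong H^0(\Omega_X^2)$. Let $\sigma$ be a generator of this space.

Suppose that $\Htil(\kx)$ is the trivial deformation. By the proof of Lemma \ref{lem:M}(i), we have $\HH_{2*}(\kx_B/k)=M(\kc)\otimes_{\Gh}\HH_{2*}(B/k)$. So there are isomorphisms $\HH_2(\kx_B/k)\cong\HH_2(X\otimes_kB/k)$, natural in the qrsp $R$-algebra $B$ and equal to the identity for $B=k$. Through these and \eqref{eqn:edge}, the class $\sigma$ gives compatible elements of the groups $H^0(C_2(B))$.

The functor $C_2$ satisfies flat descent \cite[Thm.\ 3.1]{BMS2}, and it has no negative cohomology on qrsp algebras. So these elements descend to $H^0(C_2(R))$. Therefore $\sigma$ lifts to $H^0(\kx,\Omega^2_{\kx/k})$. But the boundary map of the sequence
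\[
0\to\Omega_X^1\to\Omega^2_{\kx/k}|_X\to\Omega_X^2\to0
\]
sends $\sigma$ to $\pm\kappa\lrcorner\sigma$. As $\sigma$ is non-degenerate, $\kappa=0$.
\end{proof}

Since $\HH_2(X)$ is a line, the image of $d\wp_X$ is $\Hom(\HH_2(X),V)$ for a subspace $V\subseteq\HH_0(X)$. By \eqref{eqn:equiv}, $V$ and $V^\perp$ are stable under all autoequivalences of $\Db(X)$. Let $\Pi\subset\HH_0(X)$ be spanned by $\ch(\ko_X)$ and $\ch(\ko_x)$, for a closed point $x$. By Lemma \ref{lem:M}(ii) it is a non-degenerate plane.

Both $\ko_X$ and $\ko_x$ lift to any first order deformation of the scheme $X$. The Chern characters of the lifts are constant vectors in $\Htil(X)_\dR\otimes k[\epsilon]$; in characteristic $p$ this is the functoriality in Theorem \ref{thm:GM}. They lie in $F^0$, so they are orthogonal to the deformed line $F^1$. Hence $H^1(X,\kt_X)$ maps into $\Hom(\HH_2(X),\Pi^\perp)$. Both spaces have dimension $20$, so Lemma \ref{lem:comm} gives $\Pi^\perp\subseteq V$, that is, $V^\perp\subseteq\Pi$.

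There is a line bundle $L$ with $c_1(L)\neq0$ in $H^1(X,\Omega^1_X)$. This is clear over $\CC$, and for finite height any primitive $L$ will do \cite[Sect.\ 10]{GK}. A supersingular surface has N\'eron--Severi lattice of rank $22$ and discriminant $-p^{2\sigma_0}$ with $\sigma_0\le10$ (see \cite[Ch.\ 17, 18]{HK3}), so its intersection form is non-zero modulo $p$, and again $L$ exists. The HKR filtration of $\HH_0(X)$ has graded pieces $H^i(X,\Omega_X^i)$. The class $\ch(\ko_x)$ lies in the last step, and $\ch(L)-\ch(\ko_X)$ has leading term $c_1(L)$. So $\ch(L)\notin\Pi$.

Let $a\,\ch(\ko_X)+b\,\ch(\ko_x)\in V^\perp$. Tensoring with $L$ gives $a\,\ch(L)+b\,\ch(\ko_x)\in\Pi$, so $a=0$. Thus $V^\perp\subseteq k\cdot\ch(\ko_x)$. The spherical twist in $\ko_X$ sends $\ch(\ko_x)$ to $\ch(\ko_x)-\ch(\ko_X)$, so it does not preserve this line. Hence $V^\perp=0$, and $\wp_X$ is an isomorphism.

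\smallskip

It remains to compare the three conditions. Clearly (ii) implies (i), and Theorem \ref{thm:main2} gives the converse. An isometry is admissible if and only if it reduces to $\Psi_H$ for some equivalence $\Psi:\Db(X_1)\to\Db(X_2)$. In characteristic $p$ this is the definition, and over $\CC$ it is the Derived Torelli Theorem in the form of \cite{HMS}.

By Theorem \ref{thm:main2} and Proposition \ref{prop:lift}, condition (ii) says that $\kx_2\cong\Psi_*\kx_1$ for some $\Psi$. Since $\wp_{X_2}$ is injective, \eqref{eqn:equiv} shows that this is equivalent to $\wp_{X_2}(\kx_2)=(\Psi_H)_*\wp_{X_1}(\kx_1)$. The last equality means that $\Psi_H$ lifts to an isometry $\Htil(\kx_1)\to\Htil(\kx_2)$, which is (iii).\qed

\begin{remark}
For $R=\CC[\epsilon]$ our admissible isometries are the orientation preserving effective Hodge isometries of \cite{MS}. Indeed, by the proof above and the one in \cite{MS}, both are the isometries $\Psi_H$ for which the kernel of $\Psi$ lifts.
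\end{remark}

\subsection{Autoequivalences}

Let $\Aut(\Db(\kx))$ be the group of all $R$-linear exact autoequivalences, up to isomorphism of functors.

\begin{cor}\label{cor:auto}
Let $\kx$ be a deformation of a K3 surface $X$. Reduction identifies $\Aut(\Db(\kx))$ with the group of those $\Psi\in\Aut(\Db(X))$ for which $\Psi_H$ lifts to $\Htil(\kx)$. Hence $\Aut(\Db(\kx))$ surjects onto the group of admissible isometries of $\Htil(\kx)$, with a kernel independent of $R$ and $\kx$.
\end{cor}

\begin{proof}
Reduction is defined by Theorem \ref{thm:main2}. It does not depend on the choice of a kernel, by the last paragraph of the proof of that theorem. It is injective by Proposition \ref{prop:lift}, and its image was found in the proof of Theorem \ref{thm:main1}. Finally, an isometry has at most one lift by Theorem \ref{thm:GM}.
\end{proof}

\section{Further examples}\label{sec:examples}

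\subsection{Supersingular surfaces}

Let $p$ be odd and let $X$ be a supersingular K3 surface. Its numerical Grothendieck group $N(X)=\ZZ\oplus\mathrm{NS}(X)\oplus\ZZ$ has signature $(2,22)$. The positive planes are oriented by the basis $(1,0,-h^2/2)$, $(0,h,0)$, with $h$ ample. The degree zero part of $\Htil(X)$ is a free $W$-module of rank $24$. By Lemma \ref{lem:M}(ii), the Chern character embeds $N(X)$ in it, and the image spans after inverting $p$. In particular, an isometry of Mukai structures is determined by its restriction to $N(X)$.

\begin{prop}\label{prop:ss}
Let $\kx_1$ and $\kx_2$ be deformations over $R$ of supersingular K3 surfaces $X_1$ and $X_2$, with $p$ odd. Then $\Db(\kx_1)$ and $\Db(\kx_2)$ are $R$-linearly equivalent if and only if there is an isometry $\Htil(\kx_1)\isomor\Htil(\kx_2)$ whose reduction maps $N(X_1)$ onto $N(X_2)$ and preserves the orientation.
\end{prop}

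\begin{proof}
We show that these are exactly the admissible isometries. Let $g$ be the reduction of such an isometry. As $p>2$, HKR identifies $\HP_0(X_i/k)$ with $H^*_\dR(X_i)$. So $g$ matches the kernels of the maps $N(X_i)\otimes k\to H^*_\dR(X_i)$. The Mukai crystal of $X_i$ lies between $N(X_i)\otimes W$ and $p^{-1}N(X_i)\otimes W$, so it is determined by this kernel. Thus $g|_{N(X_1)}$ extends to an orientation preserving isomorphism of Mukai crystals marked by the $N(X_i)$. By the main theorem of \cite{Br}, every such isomorphism is induced by an equivalence $\Psi$. Then $g=\Psi_H$, since the two agree on $N(X_1)$.

Conversely, any $\Psi_H$ maps $N(X_1)$ onto $N(X_2)$, and we must check the orientation (compare the appendices of \cite{Br}). Let $j$ be the isometry of $\Htil(X_1)$ which is $1$ on the span of $\ch(\ko_{X_1})$ and $\ch(\ko_x)$, and $-1$ on its orthogonal complement. It reverses the orientation. If $\Psi_H$ did so too, then by the first part $j$ would be induced by an autoequivalence $\Theta$.

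By \cite{De}, $X_1$ lifts to a projective K3 surface $Y$ over the ring of integers of a finite extension of $W[1/p]$. Both $\ko_{X_1}$ and $\ko_x$ lift, so $j$ lifts to the Mukai structure of every Artin truncation of $Y$. By Corollary \ref{cor:auto}, the kernel of $\Theta$ lifts to all truncations, compatibly by uniqueness. It algebraizes by \cite[Prop.\ 3.6.1]{Li}, and it defines an equivalence on the generic fibre, as this is an open condition. By specialization, this equivalence fixes $(1,0,0)$ and $(0,0,1)$ and sends an ample class $h$ to $-h$. After descending to a finitely generated field and embedding it in $\CC$, we get an equivalence which reverses the orientation. This contradicts \cite{HMS}.
\end{proof}

\subsection{Formal deformations}

Let $R$ be a complete Noetherian local $\Lambda$-algebra with residue field $k$. A formal deformation, kernel or isometry is a compatible system of such objects over the rings $R/\fm^n$. Lifts of kernels and of isometries are unique. So conditions (ii) and (iii) of Theorem \ref{thm:main1} remain equivalent for formal deformations, in every characteristic. Over $\CC$ the compatibility can be dropped.

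\begin{prop}
Let $k=\CC$, and let $(\kx_{1,n})$ and $(\kx_{2,n})$ be formal deformations of K3 surfaces over $R$. If $\Db(\kx_{1,n})$ and $\Db(\kx_{2,n})$ are $R$-linearly equivalent for each $n$, then there is a formal Fourier--Mukai equivalence.
\end{prop}

\begin{proof}
The isometries $\Htil(X_1,\CC)\to\Htil(X_2,\CC)$ which match the two lines modulo $\fm^n$ form a Zariski closed set $Z_n$. The decreasing sequence $(Z_n)$ is constant from some $n_0$ on. By Theorem \ref{thm:main1}, $Z_{n_0}$ contains an orientation preserving integral isometry. It lies in every $Z_n$, so an equivalence inducing it lifts to all orders.
\end{proof}

\appendix

\section{The quadratic form in characteristic two}\label{sec:two}

Let $p=2$, and let $\kx_n$ be the universal deformation of a K3 surface $X$ over $S_n$.

\begin{prop}
There is a unique compatible system of quadratic forms $Q$ on the bundles $\Htil(\kx_n)$ with $\langle a,b\rangle=Q(a+b)-Q(a)-Q(b)$.
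\end{prop}

The form on any $\Htil(\kx)$ is defined by pull-back. By uniqueness and Proposition \ref{prop:lift}, it does not depend on the coordinates and it is preserved by equivalences.

\begin{proof}
\emph{Step 1: continuity.} Let $B$ be a qrsp ring, receiving a map from a perfectoid ring $A$. Let $B_n=B/J_n$, where $J_n$ is generated by the $n$-th powers of a Koszul-regular sequence starting with $2$. The system $L_{B_n/B}=J_n/J_n^2[1]$ is pro-zero, as $J_{2n}\subseteq J_n^2$. By \cite[Thm.\ 7.1]{BMS2}, $\pi_{2i}\THH(B;\ZZ_2)$ has a natural finite filtration whose graded pieces are the completions of $\wedge^aL_{B/A}[-a]$, for $a\le i$, and these are $2$-completely flat over $B$. The same applies to $B_n$. It follows that
\begin{equation}\label{eqn:pro}
\{\pi_i\THH(B;\ZZ_2)\otimes_BB_n\}_n\longrightarrow\{\pi_i\THH(B_n)\}_n
\end{equation}
is a pro-isomorphism for every $i$.

\smallskip

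\emph{Step 2: reduction to evenness.} Let $D$ be the $(z,y_1,\dots,y_{22})$-adic completion of the perfection of $k[z,y_1,\dots,y_{22}]$. It is a domain. The perfectoid ring $B=W(D)/(2-[z])$ is a quasisyntomic cover of $S$, and it is complete for the maximal ideal of $S$. Let $B^\bullet$ be its $2$-completed \v Cech nerve. Then $B_n^\bullet=B^\bullet\otimes_SS_n$ is the \v Cech nerve of a qrsp cover of $S_n$.

By \eqref{eqn:pro}, the spectrum $\lim_n\THH(B_n^j)$ has only even homotopy groups, and these are flat over $S$. So $\Gamma^j:=\lim_n\Gh(B_n^j)$, the graded homotopy ring of its homotopy fixed points, has no $2$-torsion. The same holds for $\lim_n\Gh^\circ(B_n^j)$. For $j=0$ we get, by \cite[Sect.\ 6]{BMS2},
\[
\Gamma^0=\pi_{2*}\mathrm{TC}^-(B;\ZZ_2)=W(D)[u,t]/(ut-\xi),\qquad\xi=2-[z].
\]

Put $\kc_n=\Dp(\kx_n)\otimes B_n^0$. By \eqref{eqn:pro}, the terms of the first spectral sequence in the proof of Lemma \ref{lem:M} form Mittag-Leffler systems in $n$. So $\lim_n\THH(\kc_n)$ has only even homotopy, and compatible bases of the $\HH_*(\kx_n/S_n)$ lift to it, and then to its homotopy fixed points. Thus $M^0=\lim_nM(\kc_n)$ is free over $\Gamma^0$, with base changes $M(\kc_n)$. The analogous limits $M^j$ are base changes of $M^0$.

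Suppose that $\langle a,a\rangle\in2\Gamma^0$ for all $a\in M^0$. Then $Q(a)=\frac12\langle a,a\rangle$ defines a quadratic form on every $M^j$. As there is no $2$-torsion, these forms are compatible with the Frobenius and with the cosimplicial maps, and they are the only ones with the given bilinear form. Lemma \ref{lem:decomplete} and descent then give the proposition.

\smallskip

\emph{Step 3: reduction to one point.} The ring $\Gamma^0/2$ embeds in $D[1/z][t^{\pm1}]$. So it suffices to show that the form is alternating on
\[
P=M^0[t^{-1}]_0\otimes_{W(D)}D[1/z].
\]
By Lemma \ref{lem:M}(iii), $P$ has a bijective Frobenius-linear endomorphism compatible with the form. Over a connected finite \'etale cover of $\operatorname{Spec}D[1/z]$ it therefore has a basis $(e_a)$ of fixed vectors. The functions $\langle e_a,e_a\rangle$ are fixed by the Frobenius, so they are constants in $\mathbb F_2$. Hence it is enough to check one geometric point of $\operatorname{Spec}D[1/z]$.

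By \cite{De}, $X$ has a projective lift over a finite extension of $W$. Let $Y$ be its base change to $\ko_C$, where $C$ is a completed algebraic closure of $W[1/2]$. Choosing compatible roots extends the classifying map $S\to\ko_C$ to $B$, and gives a point $D[1/z]\to C^\flat$. The proof of Lemma \ref{lem:M} applies to $Y$ after $2$-completion. Together with \eqref{eqn:pro} for $\ko_C$, it shows that the base change of $M^0$ is $\pi_{2*}\mathrm{TC}^-(Y;\ZZ_2)$. We are left to prove that the form on $\mathrm{TP}_0(Y;\ZZ_2)\otimes_{A_{\inf}}W(C^\flat)$ is even.

\smallskip

\emph{Step 4: the commutative case.} By \cite[Thm.\ 1.8, 1.12]{BMS2}, the ring $\mathrm{TP}_0(Y;\ZZ_2)$ has a multiplicative filtration with graded pieces $H^{2i}_{A_{\inf}}(Y)\{i\}$, for $i=0,1,2$. The involution $r$ acts on them by $(-1)^i$ \cite[Prop.\ 9.14]{BMS2}. If $f$ is the structure map of $Y$, then $\langle a,b\rangle=-f_*(r(a)b)$.

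The module is spanned by $1$ and $\mathrm{Fil}^1$, and $\langle1,1\rangle=-2$. For $a\in\mathrm{Fil}^1$, the element $-r(a)a$ of $\mathrm{Fil}^2=H^4_{A_{\inf}}(Y)\{2\}$ is the cup square of the class of $a$ in $H^2_{A_{\inf}}(Y)\{1\}$. Over $W(C^\flat)$, the ring $H^*_{A_{\inf}}(Y)$ becomes $H^*_{\text{\'et}}(Y_C,\ZZ_2)\otimes W(C^\flat)$, by \cite[Thm.\ 1.8]{BMS1}. There these squares are divisible by $2$, because the K3 lattice is even.
\end{proof}

\end{document}
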